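\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Rm}{Remark}[section]
\newtheorem{Cl}{Claim}
\newtheorem{Prop}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}

\title[Maximal operators and Sturm--Liouville operators]{Maximal and variation operators associated with arbitrary multidimensional Sturm--Liouville operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the heat maximal operator of a sum of $n$ one-dimensional Sturm--Liouville or birth and death operators, acting on separate variables, is always of weak type $(1,1)$. No growth, doubling or smoothness condition is imposed on the coefficients, and the norm is at most $Cn\log(n+1)$ with an absolute constant $C$. A bound of the same order holds for the variation operators with exponent greater than two. An example shows that these norms can grow linearly with $n$.
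\end{abstract}

\maketitle

\section{Introduction}

By Stein's maximal theorem \cite[p.~73]{St}, the maximal operator of a symmetric diffusion semigroup is bounded on $L^p$ for $1<p\le\infty$. There is no comparable general result for $p=1$, a gap that is pointed out for instance in \cite{BCDFR} and \cite{NSS}, and in discrete time the endpoint statement is false \cite{O}. For the semigroups of the classical orthogonal expansions, the weak type $(1,1)$ has therefore been proved one case at a time. Muckenhoupt \cite{M1} treated the Hermite and Laguerre settings in dimension one. In higher dimensions the Hermite case is due to Sj\"ogren \cite{Sj}, the Laguerre case to Dinger \cite{Din}, the Bessel case to Betancor, Castro and Curbelo \cite{BCC}, and the Jacobi case to Nowak and Sj\"ogren \cite{NS}. Further ranges of the parameters were covered in \cite{NSS}, and general Ornstein--Uhlenbeck semigroups in \cite{CCS1} and \cite{CCS2}. Very recently Nowak \cite{N} settled the mixed Hermite--Laguerre--Jacobi case. The proofs rest on explicit formulas or precise estimates for the heat kernels. Apart from the nonsymmetric Ornstein--Uhlenbeck semigroups, all these semigroups are tensor products of one-dimensional ones. We show that this property alone implies the weak type $(1,1)$.

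Let $I$ be an interval and let $m\neq0$ be a Radon measure on $I$. We call $(I,m)$ a \emph{string}. If $g\in L^2(m)$ has a locally absolutely continuous representative with derivative in $L^2(I,dx)$, we define $\E(g)$ as the minimum of $\int_I|g'|^2dx$ over these representatives. This is a Dirichlet form, and the associated nonnegative operator is $A=-\frac{d}{dm}\frac{d}{dx}$ with Neumann conditions. Every Sturm--Liouville operator
$$-\frac1{w(x)}\frac{d}{dx}\Big(p(x)\frac{d}{dx}\Big)\quad\text{in }L^2(w\,dx),$$
with $w$ and $1/p$ positive and locally integrable, takes this form in the variable $\int dx/p$. So does the generator of a birth and death chain with reversible measure $(m_k)$ and birth rates $(b_k)$: one places the masses $m_k$ at points $x_k$ with $x_{k+1}-x_k=1/(m_kb_k)$.

Given strings $(I_j,m_j)$ with operators $A_j$, $j=1,\dots,n$, we write
$$\m=m_1\otimes\dots\otimes m_n,\qquad \A=\sum_{j=1}^nA_j,\qquad W_t=e^{-t\A},\qquad W_*f=\sup_{t>0}|W_tf|,$$
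where $A_j$ acts on the $j$-th variable. In suprema the times are at first taken to be rational. Corollary~\ref{cor} makes this convention immaterial.

\begin{Th}\label{maximal}
There is an absolute constant $C$ such that, for every $n\ge1$ and every choice of $n$ strings,
$$\m(\{W_*f>\gamma\})\le C\,n\log(n+1)\,\frac{\|f\|_{L^1(\m)}}{\gamma},\qquad \gamma>0,\ f\in L^1(\m).$$
\end{Th}

The choice $p_j=w_j=x^{2\lambda_j}$ on $(0,\infty)$ gives \cite[Theorem~1.1]{BCC}, now with a constant that does not depend on $\lambda_1,\dots,\lambda_n$. In the same way we obtain the Hermite, Laguerre, Jacobi, mixed and symmetric Ornstein--Uhlenbeck theorems, uniformly in all the parameters. The theorem also covers $-\Delta+\nabla V\cdot\nabla$ in $L^2(e^{-V}dx)$ for every $V(x)=\sum_jV_j(x_j)$ of class $C^1$, the Charlier, Meixner, Krawtchouk and Hahn semigroups, and all products of these examples. The estimate passes to any semigroup dominated by $W_t$. Thus one may impose Dirichlet conditions or add a nonnegative potential, and the potential need not have separated variables.

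The next statement is known for $f\in L^2(\m)$ (see \cite[Chapter~III]{St} and \eqref{JR} below). Theorem~\ref{maximal} extends it to $L^1(\m)$ by density.

\begin{Cor}\label{cor}
If $f\in L^1(\m)$, the functions $W_tf$ can be chosen so that, for almost every $x$, the map $t\mapsto W_tf(x)$ is continuous on $(0,\infty)$, tends to $f(x)$ as $t\to0^+$, and has a finite limit as $t\to\infty$.
\end{Cor}

The paper \cite{BCC} also studies the Riesz transforms and the heat $g$-function. For Riesz transforms the obstacle method of \cite{OSS} now gives universal endpoint bounds, for instance on every complete manifold \cite{CJLL}, and such a bound also holds for the Poisson $g$-function \cite{LLL}. The heat $g$-function has no bound that is uniform over strings, even for $n=1$ (Remark~\ref{gfunction}). The oscillation of the semigroup can nevertheless be controlled through the variation operators
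$$V_\beta f(x)=\sup_{0<t_0<\dots<t_k}\Big(\sum_{i=1}^k|W_{t_i}f(x)-W_{t_{i-1}}f(x)|^\beta\Big)^{1/\beta}.$$
For Ornstein--Uhlenbeck semigroups their weak type $(1,1)$ was proved by Casarino, Ciatti and Sj\"ogren \cite{CCS3}.

\begin{Th}\label{variation}
Let $2<\beta<\infty$. There is a constant $C_\beta$, depending only on $\beta$, such that for every $n\ge1$ and every choice of $n$ strings,
$$\m(\{V_\beta f>\gamma\})\le C_\beta\,n\log(n+1)\,\frac{\|f\|_{L^1(\m)}}{\gamma},\qquad \gamma>0,\ f\in L^1(\m).$$
\end{Th}

For the Euclidean heat semigroup the weak type norm of $W_*$ is $O(\log n)$ by \cite{SS}, and even $O(\log\log n)$ by \cite{WYZ}. Nothing of this kind is true for general products.

\begin{Th}\label{lower}
There is an absolute constant $c>0$ with the following property. For every $n\ge1$ there exist $n$ finite birth and death chains, with $\m$ a probability measure, and a function $f\ge0$ with $\|f\|_{L^1(\m)}=1$, such that $\m(\{W_*f>cn\})\ge1/4$.
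\end{Th}

The chains can be replaced by differential operators with smooth coefficients (Remark~\ref{smooth}). In this example $W_tf\to1$ as $t\to\infty$, so $V_\beta f\ge W_*f-1$. Hence the dependence on $n$ in Theorems~\ref{maximal} and~\ref{variation} is optimal up to the logarithmic factor. We do not know whether this factor can be removed.

We list the known inequalities that will be used. The Hopf--Dunford--Schwartz theorem \cite[VIII.7]{DS} gives, with an absolute constant,
\begin{equation}\label{Hopf}
\m\Big(\Big\{\sup_{T>0}\frac1T\int_0^TW_t|f|\,dt>\gamma\Big\}\Big)\le \frac C\gamma\|f\|_1 .
\end{equation}
By \cite{JR} and \cite{LX}, every symmetric Markov semigroup satisfies
\begin{equation}\label{JR}
\|V_\kappa g\|_2\le C_\kappa\|g\|_2,\qquad 2<\kappa<\infty.
\end{equation}
The constant depends only on $\kappa$, as one sees by taking disjoint unions. The weighted Hardy inequality \cite{M2} states that, for a finite measure $m$ on $[a,b]$,
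\begin{equation}\label{Muck}
\int_{[a,b]}\Big(\int_x^b|g(\xi)|\,d\xi\Big)^2dm(x)\le4\Big(\sup_{a\le\eta\le b}m([a,\eta])(b-\eta)\Big)\int_a^b|g|^2d\xi .
\end{equation}
Finally, let $\psi^*$ be the decreasing rearrangement of $\psi\ge0$ and let $\psi^{**}(t)=t^{-1}\int_0^t\psi^*$. The inequalities of Hardy and of Hardy and Littlewood give
\begin{equation}\label{Hardy}
\int_0^\infty\psi^{**}(t)^2dt\le4\|\psi\|_{L^2(m)}^2,\qquad \int\psi\omega\,dm\le M\psi^{**}(M),
\end{equation}
the latter whenever $0\le\omega\le1$ and $\int\omega\,dm\le M$.

Our starting point is the energy estimate for the truncation $\min(W_tf,1)$, familiar from parabolic equations with measure data \cite{BG}. As in \cite{SS}, where partial balayage is used instead, a quadratic estimate of this kind controls the maximal function at a cost that depends on the number of time scales involved. For general strings that number is unbounded. We deal with this by means of two universal one-dimensional facts. Below a critical time scale, which depends on the point, positive solutions cannot decrease much. This is a one-sided Harnack inequality in the spirit of \cite{LY}. Above the critical scale, a Carleson type estimate shows that the contributions of all the scales are absolutely summable.

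Theorems~\ref{maximal}, \ref{variation} and \ref{lower} are proved in Sections~2, 3 and 4, respectively.

The letters $C$ and $c$ stand for positive absolute constants whose values may vary. We put $\D=\{2^k:k\in\mathbb Z\}$, and the variables $r$, $\rho$ and $T$ always belong to $\D$. Integrals written without a measure are Lebesgue integrals.

\section{Proof of Theorem~\ref{maximal}}

We say that a string is \emph{finite} when $m$ is a finite sum of point masses. We first reduce the problem to this case. Then we prove two estimates for a single finite string, and finally we combine them on the product.

\begin{Prop}\label{reduction}
It is enough to prove Theorems~\ref{maximal} and~\ref{variation} for finite strings.
\end{Prop}

\begin{proof}
Let $(I,m)$ be a string, and exhaust $I$ by compact intervals $I^k$ of positive mass. Divide $I^k$ into finitely many intervals $Q$ with $|Q|m(Q)\le1/k$, and choose $x_Q\in Q$. Put $m^k=\sum_Q m(Q)\delta_{x_Q}$, and let $A^k$ be its operator. The map $U_kg=\sum_Q g(x_Q)\one_Q$ is an isometry of $L^2(m^k)$ into $L^2(m)$. For locally absolutely continuous $g$,
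\begin{equation}\label{approx}
\int_{I^k}|U_kg-g|^2dm\le\frac1k\int_I|g'|^2 .
\end{equation}
Fix a real $f\in L^2(m)$, and let $g_k$ minimize
$$\Lambda_k(g)=\int_I|g'|^2+\|U_kg\|_2^2-2\langle U_kg,f\rangle .$$
Then $U_kg_k=U_k(1+A^k)^{-1}U_k^*f$. Let $\Lambda$ be the same functional without $U_k$.

Since $\Lambda_k(g_k)\le0$, the sequences $g_k'$ and $U_kg_k$ are bounded in $L^2(dx)$ and $L^2(m)$, respectively. By \eqref{approx} and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $g_k$ converges locally uniformly to some $g$, while $g_k'\to g'$ and $U_kg_k\to g$ weakly. For every locally absolutely continuous $\psi\in L^2(m)$ with $\psi'\in L^2(dx)$,
$$\Lambda(g)\le\liminf\Lambda_k(g_k)\le\limsup\Lambda_k(g_k)\le\lim\Lambda_k(\psi)=\Lambda(\psi).$$
Hence $g=(1+A)^{-1}f$. Taking $\psi=g$ we also get $\|U_kg_k\|_2\to\|g\|_2$. Therefore $U_k(1+A^k)^{-1}U_k^*\to(1+A)^{-1}$ strongly. We apply the function $s\mapsto e^{-t(1/s-1)}$, which is continuous on $[0,1]$ and vanishes at $0$, and obtain $U_ke^{-tA^k}U_k^*\to e^{-tA}$ strongly.

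Tensor products inherit this convergence. The tensor product of the maps $U_k$ preserves distribution functions, and its adjoint is a contraction in $L^1$. So the estimates pass to the limit when $f\in L^1\cap L^2$ and the times are restricted to a finite set. Density and monotone convergence remove these restrictions.
\end{proof}

We now fix a finite string and a number $T\in\D$. We may take $I=\R$. Let $X$ be the set of atoms. A function on $X$ is identified with its continuous extension that is affine between consecutive atoms and constant on the two remaining half-lines. Then $(Ag)\,m=-g''$. We write $P_t=e^{-tA}$, and $p_t(x,y)$ is its kernel with respect to $m$. The first time at which the associated Markov chain belongs to a set $S$ is denoted by $H_S$.

The diagonal of the Green function will serve as a local unit of length, an idea that we take from \cite{DH}. Let $\varphi_-$ and $\varphi_+$ be positive solutions of $T\varphi''=\varphi m$ that are constant near $-\infty$ and near $+\infty$, respectively. We normalize them by $\varphi_-'\varphi_+-\varphi_-\varphi_+'=1$. Note that $\varphi_-'\ge0\ge\varphi_+'$. Put
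$$G(\xi,\eta)=\varphi_-(\min(\xi,\eta))\,\varphi_+(\max(\xi,\eta)),\qquad G(\xi)=G(\xi,\xi).$$
On $X\times X$ this is the kernel of $(T^{-1}+A)^{-1}$. The normalization shows that $G(\cdot)$ and $G(\xi,\cdot)$ are $1$-Lipschitz, and that $\int G(\xi,\eta)\,dm(\eta)=T$. Consequently
\begin{equation}\label{mass}
m(\{\eta:|\eta-\xi|\le G(\xi)/2\})\le 2T/G(\xi).
\end{equation}
The function $a=\varphi_\pm'/\varphi_\pm$ satisfies $a'+a^2=m/T$ and is $O(1/|\xi|)$ at infinity. For a real function $y$ on $X$, integration by parts gives
$$\int y^2a^2=\frac1T\int y^2dm+2\int yy'a\le\frac1T\int y^2dm+\frac12\int y^2a^2+2\E(y).$$
Since $1/G=\varphi_-'/\varphi_--\varphi_+'/\varphi_+$, it follows that
\begin{equation}\label{Ot}
\int_\R\frac{|y|^2}{G^2}\le\frac8T\|y\|_{L^2(m)}^2+16\,\E(y).
\end{equation}
This inequality extends at once to functions with values in a Hilbert space.

We call \emph{cells} the maximal dyadic intervals $Q=[w,w+h)$ such that $16h\le\inf_QG$. They form a partition of $\R$. By maximality, $16h\le G\le34h$ on $Q$. On $J=[w-h,w+2h]$ we have $15h\le G\le35h$, so the intervals $J$ have bounded overlap. For $\xi\in J$ we define
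$$s_Q^-(\xi)=\max_{w-h\le\eta\le\xi}m([w-h,\eta])(\xi-\eta),\qquad s_Q^+(\xi)=\max_{\xi\le\eta\le w+2h}m([\eta,w+2h])(\eta-\xi).$$
These functions are continuous. The first is nondecreasing and the second is nonincreasing. The critical time scale at $x\in Q$ is
$$\sigma(x)=\min(s_Q^-(x),s_Q^+(x)).$$

\begin{Prop}\label{harnack}
There is an absolute constant $C_0\ge1$ such that, for all $x,y\in X$ with $\sigma(x)>0$,
$$\partial_tp_t(x,y)\ge-\frac{C_0}{\sigma(x)}\,p_t(x,y),\qquad t\ge T .$$
\end{Prop}

\begin{proof}
It suffices to treat $t=T$, because we can then apply $P_{t-T}$ in the variable $y$. Let $Q=[w,w+h)$ be the cell of $x$, and write $\sigma=\sigma(x)$. For a bounded open interval $O$, let $\lambda(O)$ be the infimum of $\int|g'|^2/\int|g|^2dm$ over $g\in H^1_0(O)$.

Let $\eta$ realize the maximum in $s_Q^-(x)$. Consider the trapezoidal function that equals $1$ on $[w-h,\eta]$ and vanishes outside $(w-2h,x)$. Its energy is $h^{-1}+(x-\eta)^{-1}\le3/(x-\eta)$. This and the symmetric argument show that
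\begin{equation}\label{eig}
\lambda((x-3h,x))\le3/\sigma,\qquad\lambda((x,x+3h))\le3/\sigma .
\end{equation}
By \eqref{mass} we also have $\sigma\le 2h\,m(J)\le T$.

Suppose first that $|x-y|\ge3h$, say $y<x$. Let $A_O$ be the principal submatrix of the tridiagonal matrix $A$ indexed by $X\cap O$, and let $d_O(z)=\det(z+A_O)$. By Cramer's rule there is $b>0$ such that, for $z>0$,
$$[(z+A)^{-1}]_{xy}=b\,\frac{d_{(-\infty,y)}(z)\,d_{(x,\infty)}(z)}{d_\R(z)}
=b\,\frac{[(z+A)^{-1}]_{xx}\,[(z+A_{(-\infty,x)})^{-1}]_{yy}}{d_{(y,x)}(z)} .$$
By \eqref{eig}, the number $\lambda=\lambda((y,x))$ is at most $3/\sigma$. In particular it is finite, and it is the smallest eigenvalue of $A_{(y,x)}$. Thus $(z+\lambda)[(z+A)^{-1}]_{xy}$ is a product of Laplace transforms of nonnegative functions. Since $p_0(x,y)=0$, this means that $\partial_tp_t(x,y)+\lambda p_t(x,y)\ge0$ for every $t>0$.

Suppose now that $|x-y|<3h$. Let $O=(x-6h,x+6h)$ and $x'\in\{x,y\}$. By \eqref{mass} and \eqref{eig}, $m(O)\le T/(8h)$ and $\lambda(O)\le3/\sigma$. Let $\phi\ge0$ be a minimizer for $\lambda(O)$, normalized in $L^2(m)$. It is concave on $O$, so $\phi(x')^2\ge\max\phi^2/16\ge1/(16m(O))$. The semigroup $P_t$ dominates the one with Dirichlet conditions on $\partial O$, and hence
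$$p_T(x',x')\ge e^{-\lambda(O)T}\phi(x')^2\ge e^{-3T/\sigma}\frac h{2T}.$$
On the other hand, the inequality $e^{-s/2}\le2/(1+s)$ and the spectral theorem give $p_{T/2}(x',x')\le2G(x')/T\le74h/T$. The function $t\mapsto\log p_t(x',x')$ is convex and nonincreasing. Therefore
\begin{equation}\label{diag}
0\le-\partial_t\log p_t(x',x')\big|_{t=T}\le\frac2T\log\frac{p_{T/2}(x',x')}{p_T(x',x')}\le\frac C\sigma .
\end{equation}
Next, $\mathbb E_xe^{-H_{\{y\}}/T}=G(x,y)/G(y)\ge10/13$, because $G(y)\ge13h$. This forces $\mathbb P_x(H_{\{y\}}\le T)\ge1/2$. By the strong Markov property, $p_T(x,y)\ge p_T(y,y)/2$. In the same way, $p_T(x,y)\ge p_T(x,x)/2$. The kernel $-\partial_tp_t$ is positive semidefinite, so \eqref{diag} yields, at $t=T$,
$$|\partial_tp_t(x,y)|\le\frac C\sigma\,p_T(x,x)^{1/2}p_T(y,y)^{1/2}\le\frac{2C}\sigma\,p_T(x,y).\qedhere$$
\end{proof}

We turn to the scales above $\sigma$. Define
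$$S_r=\{x\in X:\sigma(x)\le r\},\qquad\chi_r(x)=\mathbb E_x\exp(-H_{S_r}/r).$$
These equilibrium potentials satisfy
\begin{equation}\label{chi}
\one_{S_r}\le\chi_r\le\chi_{2r}\le1,\qquad P_t\chi_r\le e^{t/r}\chi_r,\qquad r\chi_r''=\chi_r\,m\ \text{ on }\R\setminus S_r .
\end{equation}
If the sum in the next proposition were replaced by an $\ell^2$ sum, the estimate would follow from the spectral theorem. The factors $\chi_{2^Nr}$ make an $\ell^1$ sum possible.

\begin{Prop}\label{carleson}
Let $g$ be a function on $X$ with values in a Hilbert space, and let $N\ge1$ be an integer. Then
$$\Big\|\sum_{r\le T}\chi_{2^Nr}\,\frac{|g-P_rg|}{\sqrt r}\Big\|_{L^2(m)}^2\le CN\,\E(g).$$
\end{Prop}

The main step of the proof concerns a single cell $Q=[w,w+h)$. For functions on $J$ we write
$$D_r(y)=r\int_J|y'|^2,\qquad\|y\|_{(r)}^2=\int_J|y|^2dm+D_r(y),$$
and $\langle\cdot,\cdot\rangle_{(r)}$ is the corresponding pairing. Let $s=s_Q^-$ and
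$$q_r=\max\{\xi\in J:s(\xi)\le r\},\qquad K_r=\{w\}\cup\{\xi\in\overline Q:\xi\le q_r\}.$$
Let $\omega_r$ minimize $\|\cdot\|_{(r)}$ among the functions in $H^1_0(J)$ that equal $1$ on $K_r$. Then $0\le\omega_r\le1$, and $r\omega_r''=\omega_rm$ in the interior of $J\setminus K_r$.

\begin{Cl}\label{local}
Let $y_r$, $r\in\D$, be Lipschitz functions on $J$ with values in a Hilbert space, only finitely many of them nonzero. Suppose that the numbers $e_r\ge0$ satisfy
\begin{equation}\label{hyp}
\|y_r\|_{(r)}^2+\frac rh\sup_J|y_r|^2\le e_r^2,\qquad\Big|\int_Jy_r\,\omega\,dm\Big|\le e_rD_r(\omega)^{1/2}
\end{equation}
for every scalar $\omega\in H^1_0(J)$. Then
$$\int_Q\Big(\sum_r\omega_r|y_r|\Big)^2dm\le C\sum_re_r^2 .$$
\end{Cl}

\begin{proof}
We may assume that $m(J)>0$. Put $\mu(\xi)=m([w-h,\xi])$, $I_r=[w-h,q_{2r}]$ and $\mu_r=m(I_r)$. Either $I_r=J$ or $s(q_{2r})=2r$, so $\mu_r>0$. Let $E_ry$ be the mean of $y$ on $I_r$ with respect to $m$. By \eqref{Muck},
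\begin{equation}\label{poincare}
\int_{I_r}|y-E_ry|^2dm\le\int_{I_r}|y-y(q_{2r})|^2dm\le8D_r(y).
\end{equation}
On $I_r$ we have $\mu(\xi)\le\min(\mu_r,2r/(q_{2r}-\xi))$, and hence $\int_{I_r}\mu^2\le4r\mu_r$. This gives
\begin{equation}\label{endpoint}
|y(q_{2r})-E_ry|^2=\Big|\frac1{\mu_r}\int_{I_r}\mu\,y'\Big|^2\le\frac{4r}{\mu_r}\int_J|y'|^2 .
\end{equation}

We split $y_r$ into three parts. Let $\zeta$ be the trapezoidal function that equals $1$ on $Q$ and vanishes at the ends of $J$. If $q_r<w$, we put $c_r=y_r(w)$ and $u_r=0$. If $q_r\ge w$, we put
$$c_r=E_ry_r,\qquad u_r=\zeta\theta_r(y_r-c_r).$$
Here $\theta_r\equiv1$ when $I_r=J$. Otherwise $\theta_r$ equals $1$ to the left of $q_r$, equals $0$ to the right of $q_{2r}$, and is affine in between. In that case $s(q_r)=r$ and $s(q_{2r})=2r$, so $\ell=q_{2r}-q_r\ge r/\mu_r$. Then \eqref{endpoint} shows that $|y_r-c_r|^2\le9\ell\int_J|y_r'|^2$ on $[q_r,q_{2r}]$, where $|\theta_r'|=1/\ell$. In every case $|y_r-c_r|^2\le3h\int_J|y_r'|^2$ on $J$. Together with \eqref{poincare} and \eqref{hyp}, these bounds give
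\begin{equation}\label{pieces}
\|u_r\|_{(r)}+\|\zeta y_r\|_{(r)}\le Ce_r .
\end{equation}
The function
$$z_r=\zeta y_r-u_r-c_r\omega_r$$
vanishes on $K_r\cup\partial J$. By the minimality of $\omega_r$ we have $\langle z_r,\omega_r\rangle_{(r)}=0$. Writing $M_r=\|\omega_r\|_{(r)}^2$, we obtain
\begin{equation}\label{orth}
\|z_r\|_{(r)}\le Ce_r,\qquad c_rM_r=\langle\zeta y_r-u_r,\omega_r\rangle_{(r)} .
\end{equation}
On $Q$,
$$\omega_r|y_r|\le\omega_r|z_r|+|c_r|\omega_r^2+|u_r| .$$
We estimate the three resulting sums in $L^2(J,m)$. To argue by duality, fix $\psi\ge0$ of norm one in this space.

\emph{The first sum.} For $F\in L^2(J,m)$, let $R_rF$ be the solution of $-rv''+vm=Fm$ in the interior of $J\setminus K_r$ that vanishes on $K_r\cup\partial J$. The operator $R_r$ has a symmetric nonnegative kernel. The function $v=\omega_r+\frac12R_r\omega_r$ satisfies $2rv''\ge vm\ge0$ in the interior of $J\setminus K_r$. By convexity $v\le1$, and the maximum principle on $J\setminus K_{2r}$ then gives $v\le\omega_{2r}$. That is,
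\begin{equation}\label{increment}
0\le R_r\omega_r\le2(\omega_{2r}-\omega_r).
\end{equation}
Using the symmetry of the kernel, we deduce that
$$\|R_r(\omega_r\psi)\|_{(r)}^2=\int\omega_r\psi\,R_r(\omega_r\psi)\,dm\le\int\psi^2\omega_rR_r\omega_r\,dm\le2\int\psi^2(\omega_{2r}-\omega_r)\,dm .$$
The sum over $r$ of the right hand sides is at most $2$. By \eqref{orth},
$$\sum_r\int\psi\,\omega_r|z_r|\,dm=\sum_r\langle R_r(\omega_r\psi),|z_r|\rangle_{(r)}\le C\Big(\sum_re_r^2\Big)^{1/2}.$$

\emph{The second sum.} We claim that
\begin{equation}\label{cr}
|c_r|M_r\le Ce_r\sqrt{b_r},\qquad\text{where}\quad b_r=D_r(\omega_r)+\int_{(q_r,q_{2r}]}\omega_r^2\,dm .
\end{equation}
By \eqref{pieces}, the gradient part of the pairing in \eqref{orth} is at most $Ce_rD_r(\omega_r)^{1/2}$. Since $D_r(\omega_r)\ge r/h$, we have $D_r(\zeta\omega_r)\le6D_r(\omega_r)$. So \eqref{hyp} gives the same bound for $\int\zeta y_r\omega_r\,dm$. Finally, when $q_r\ge w$,
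$$\int u_r\omega_r\,dm=\int_{I_r}(y_r-c_r)\big(\zeta\omega_r-E_r(\zeta\omega_r)\big)\,dm-\int_{I_r}(y_r-c_r)(1-\theta_r)\zeta\omega_r\,dm .$$
By \eqref{poincare}, both terms have norm at most $Ce_r\sqrt{b_r}$. This proves \eqref{cr}.

The function $\omega_r$ is admissible in the definition of $\omega_{r/2}$, so $M_{r/2}\le M_r-D_r(\omega_r)/2$. Moreover, the intervals $(q_\rho,q_{2\rho}]$ are disjoint, and $\omega_\rho$ is nondecreasing in $\rho$ by \eqref{increment}. Hence $\sum_{\rho\le r}b_\rho\le3M_r$. Since $\psi^{**}$ is nonincreasing, \eqref{Hardy} gives
$$\sum_rb_r\,\psi^{**}(M_r)^2\le\int_0^\infty\psi^{**}(t/3)^2dt\le12 .$$
From \eqref{Hardy} and \eqref{cr} we conclude that
$$\sum_r|c_r|\int\psi\,\omega_r^2\,dm\le C\sum_re_r\sqrt{b_r}\,\psi^{**}(M_r)\le C\Big(\sum_re_r^2\Big)^{1/2}.$$

\emph{The third sum.} Choose $r_0\in\D$ such that $y_r=0$ for $r<r_0$. Below we only use indices that are at least $r_0$. The function $u_r$ vanishes outside $I_r$. For $x\in I_r$, let $\rho(x)$ be the least $\rho$ with $x\in I_\rho$. Then
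\begin{equation}\label{chain}
|u_r(x)|\le|y_r(x)-E_{\rho(x)}y_r|+\sum_{\rho<r}\one_{I_\rho}(x)\,|E_\rho y_r-E_{2\rho}y_r| .
\end{equation}
By \eqref{poincare}, $\|y_r-E_\rho y_r\|_{L^2(I_\rho,m)}\le(8\rho/r)^{1/2}e_r$. Put $\tilde e_\rho=\sum_{r\ge\rho}(\rho/r)^{1/2}e_r$, so that $\sum\tilde e_\rho^{\,2}\le C\sum e_r^2$. On each of the disjoint sets $\{\rho(x)=\rho\}$, the sum over $r$ of the first terms in \eqref{chain} has norm at most $C\tilde e_\rho$. These terms therefore satisfy the required bound.

The function $\one_{I_\rho}/\mu_\rho-\one_{I_{2\rho}}/\mu_{2\rho}$ has integral zero and norm $(\mu_\rho^{-1}-\mu_{2\rho}^{-1})^{1/2}$. Pairing it with $y_r-E_{2\rho}y_r$, we see that the sum over $r$ of the remaining terms in \eqref{chain} is at most
$$C\sum_\rho\tilde e_\rho\,(\mu_\rho^{-1}-\mu_{2\rho}^{-1})^{1/2}\one_{I_\rho}.$$
Its integral against $\psi$ is at most $C(\sum e_r^2)^{1/2}$, because
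$$\sum_\rho(\mu_\rho^{-1}-\mu_{2\rho}^{-1})\Big(\int_0^{\mu_\rho}\psi^*\Big)^2\le\int_0^\infty\psi^{**}(t)^2dt\le4 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{carleson}]
Let $K_r^+$ and $\omega_r^+$ be the mirror versions of $K_r$ and $\omega_r$, defined with $s_Q^+$ and the right end of $Q$. Then $S_r\cap Q\subset K_r\cup K_r^+$. By \eqref{chi} and the maximum principle on the open interval $Q\setminus(K_r\cup K_r^+)$, we have
\begin{equation}\label{dom}
\chi_r\le\omega_r+\omega_r^+\quad\text{on }Q.
\end{equation}

For each $\rho\le T$, let $y_\rho$ belong to the spectral subspace of $A$ for the interval $[1/\rho,2/\rho)$. Only finitely many of these subspaces are nontrivial. Write $y_\rho=\rho A\tilde y_\rho$ with $\tilde y_\rho$ in the same subspace. Then $\int y_\rho\omega\,dm=\rho\int\tilde y_\rho'\omega'$ for $\omega\in H_0^1(J)$, so \eqref{hyp} holds with
$$e_{\rho,Q}^2=\|y_\rho\|_{(\rho)}^2+\frac\rho h\sup_J|y_\rho|^2+D_\rho(\tilde y_\rho).$$
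We have $h^{-1}\sup_J|y|^2\le C\int_J(|y|^2G^{-2}+|y'|^2)$. The bounded overlap of the intervals $J$, the estimate \eqref{Ot} and the condition $\rho\le T$ now give $\sum_Qe_{\rho,Q}^2\le C\|y_\rho\|_2^2$. Thus Claim~\ref{local}, its mirror version and \eqref{dom} prove the case $k=0$ of
\begin{equation}\label{shift}
\Big\|\sum_{\rho\le T}\chi_{2^k\rho}|y_\rho|\Big\|_2^2\le C(1+|k|)\sum_{\rho\le T}\|y_\rho\|_2^2,\qquad k\in\mathbb Z .
\end{equation}
The case $k<0$ follows by monotonicity. For $k>0$ we use the Cauchy--Schwarz inequality and the pointwise bound $\sum_\rho(\chi_{2^k\rho}-\chi_\rho)^2\le\sum_\rho(\chi_{2^k\rho}-\chi_\rho)\le k$.

Now decompose $g=g_\infty+\sum_{\rho\le T}g_\rho$ according to the spectral intervals $[0,1/T)$ and $[1/\rho,2/\rho)$. The first piece satisfies $r^{-1/2}\|g_\infty-P_rg_\infty\|_2\le(r/T)^{1/2}\E(g)^{1/2}$, which can be summed over $r\le T$. For the other pieces we write $r=2^k\rho$ and apply \eqref{shift}, with $N+k$ in place of $k$, to
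$$y_\rho=(2^k\rho)^{-1/2}(g_\rho-P_{2^k\rho}g_\rho),\qquad\|y_\rho\|_2^2\le2^{2-|k|}\E(g_\rho).$$
Their total contribution to the norm is at most
$$C\sum_{k\in\mathbb Z}2^{-|k|/2}(1+N+|k|)^{1/2}\E(g)^{1/2}\le C(N\E(g))^{1/2}.\qedhere$$
\end{proof}

We now consider a product of $n$ finite strings. We write $\E_j(g)=\langle A_jg,g\rangle_{L^2(\m)}$ and, from here on, $\E=\sum_j\E_j$. Let $f\ge0$ and
$$v(t)=v(x,t)=\min(W_tf(x),1).$$
Put $\Phi(u)=\int_0^u\min(s,1)\,ds$, so that $0\le\Phi(u)\le u$. Truncation is nondecreasing and $1$-Lipschitz. Hence
$$-\frac d{dt}\int\Phi(W_tf)\,d\m=\langle\A W_tf,v(t)\rangle\ge\E(v(t)),$$
and integration gives
\begin{equation}\label{energy}
\int_0^\infty\E(v(t))\,dt\le\|f\|_1 .
\end{equation}

\begin{Prop}\label{drops}
Let $0<\varepsilon\le1$. There are functions $F_T\ge0$, $T\in\D$, such that
$$\sum_T\|F_T\|_2^2\le Cn\log(2n/\varepsilon)\|f\|_1$$
and, for every $x$ and every finite family of nonoverlapping intervals $[t_i,t_i']\subset[T,2T]$,
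$$\sum_i\big(v(x,t_i)-v(x,t_i')-\varepsilon\big)_+^2\le F_T(x)^2 .$$
\end{Prop}

\begin{proof}
Let $N$ be the least integer with $2^N\ge4C_0n/\varepsilon$. Fix $T$, and let $\sigma_j$, $\chi_r^j$ and $P_r^j$ be the objects defined above for the $j$-th string. For $r\le T$ put $\alpha_r^j=\chi_{2^Nr}^j$, and consider the positive operator in the $j$-th variable
$$B_r^jg=\alpha_r^j\,P_r^jg+(1-\alpha_r^j)\,e^{-C_0r/\sigma_j}g .$$
The second term is present only where $\sigma_j>2^Nr$. Clearly $B_r^j1\le1$. By \eqref{chi},
$$(B_r^j)^*1\le P_r^j\alpha_r^j+1-\alpha_r^j\le\exp(2^{-N}).$$
Schur's test and the choice of $N$ give
\begin{equation}\label{Schur}
\|B_r^1\cdots B_r^{j-1}\|_{L^2\to L^2}\le e,\qquad j=1,\dots,n .
\end{equation}

Let $\tau\ge T$. By Proposition~\ref{harnack}, $P_r^jg\ge B_r^jg$ when $g=p_\tau^j(\cdot,y_j)$. The function $W_\tau f$ is a nonnegative combination of tensor products of such kernels. So $W_{\tau+r}f\ge B_r^1\cdots B_r^nW_\tau f$, and it follows that $v(\tau+r)\ge B_r^1\cdots B_r^nv(\tau)$. Since $0\le v\le1$,
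$$v-B_r^jv\le\alpha_r^j|v-P_r^jv|+\delta_r^j,\qquad\text{where}\quad\delta_r^j=\frac{C_0r}{\sigma_j}\one_{\{\sigma_j>2^Nr\}} .$$
We now use the identity $1-B_r^1\cdots B_r^n=\sum_jB_r^1\cdots B_r^{j-1}(1-B_r^j)$. The functions $\alpha_r^j$ and $\delta_r^j$ depend only on $x_j$, and we obtain
\begin{equation}\label{onestep}
v(x,\tau)-v(x,\tau+r)\le\delta_r(x)+\Gamma_r(x,\tau),
\end{equation}
where $\delta_r=\sum_j\delta_r^j$, $\Gamma_r=\sum_j\Gamma_r^j$ and
$$\Gamma_r^j(\cdot,\tau)=\alpha_r^j\,B_r^1\cdots B_r^{j-1}|v(\tau)-P_r^jv(\tau)| .$$
Summing a geometric series, we get $\sum_r\delta_r\le2C_0n2^{-N}\le\varepsilon/2$.

Define
$$F_T(x)=2\sum_{r\le T}\Big(\frac1r\int_T^{2T}\Gamma_r(x,\tau)^2d\tau\Big)^{1/2}.$$
To estimate the contribution of $\Gamma_r^j$, we regard $v$ as a function of $x_j$ with values in the space $\mathcal H$ of square integrable functions of the other variables and of $\tau\in[T,2T]$. By \eqref{Schur},
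$$\|\Gamma_r^j(x_j)\|_{\mathcal H}\le e\,\alpha_r^j(x_j)\,\|(v-P_r^jv)(x_j)\|_{\mathcal H}.$$
Minkowski's inequality and Proposition~\ref{carleson} yield
$$\|F_T\|_2\le C\sum_{j=1}^n\Big(N\int_T^{2T}\E_j(v(\tau))\,d\tau\Big)^{1/2}\le C\Big(nN\int_T^{2T}\E(v(\tau))\,d\tau\Big)^{1/2}.$$
The first assertion now follows from \eqref{energy}.

For the second one, fix $x$ and $T\le t<t'\le2T$. Let $v_\Delta$ denote the mean of $v(x,\cdot)$ on a time interval $\Delta$. If $\Delta$ and $\Delta+r$ are contained in $[t,t']$ and $|\Delta|\ge r$, then \eqref{onestep} gives
$$v_\Delta-v_{\Delta+r}\le d_r:=\delta_r(x)+\Big(\frac1r\int_t^{t'}\Gamma_r(x,\tau)^2d\tau\Big)^{1/2}.$$
Choose $\rho\in\D$ with $\rho\le t'-t<2\rho$. For $r<\rho$ we get
$$v_{[t,t+r]}-v_{[t,t+2r]}\le d_r/2,\qquad v_{[t'-2r,t']}-v_{[t'-r,t']}\le d_r/2 .$$
Translating $[t,t+\rho]$ according to the binary expansion of $t'-t-\rho$, we also get
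$$v_{[t,t+\rho]}-v_{[t'-\rho,t']}\le\sum_{r<\rho}d_r.$$
We add these inequalities and use the continuity of $v(x,\cdot)$. The result is
$$v(x,t)-v(x,t')\le\varepsilon+2\sum_{r\le T}\Big(\frac1r\int_t^{t'}\Gamma_r(x,\tau)^2d\tau\Big)^{1/2}.$$
Applying this to each $[t_i,t_i']$ and using Minkowski's inequality in the index $i$ completes the proof.
\end{proof}

We can now prove Theorem~\ref{maximal}. By Proposition~\ref{reduction}, positivity and homogeneity, we may assume that the strings are finite, $f\ge0$ and $\gamma=1$. Take $\varepsilon=1/8$ in Proposition~\ref{drops}. The set where $\sum_TF_T^2>1/64$ has measure at most $Cn\log(n+1)\|f\|_1$.

Let $x$ lie outside this set. Then $v(x,\cdot)$ decreases by at most $1/4$ between any two times in the same interval $[T,2T]$. If $W_tf(x)>1$ for some $t\in[T,2T]$, it follows that $v(x,\tau)\ge1/2$ for every $\tau\in[2T,4T]$. Hence
$$\frac1{4T}\int_0^{4T}W_\tau f(x)\,d\tau\ge\frac14 .$$
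By \eqref{Hopf}, the points where this happens for some $T$ form a set of measure at most $C\|f\|_1$. This proves the theorem. \qed

\section{Proof of Theorem~\ref{variation}}

In this section the constants may depend on $\beta$, and we fix $\kappa=(2+\beta)/2$. By Proposition~\ref{reduction}, sublinearity and homogeneity, it suffices to prove the following for finite strings and $f\ge0$: outside a set of measure at most $Cn\log(n+1)\|f\|_1$, we have $V_\beta f\le C$. By Theorem~\ref{maximal} we may discard the set $\{W_*f>1\}$. At the remaining points $W_tf=v(t)$ for all $t$, so we only need to estimate the variation of $v$.

Proposition~\ref{drops} controls the decrease of $v$ inside each interval $[T,2T]$. For longer intervals we use the following decomposition.

\begin{Cl}\label{long}
We can write $v(t)=U(t)+W_tg+R(t)$, where $U(x,t)$ is nondecreasing in $t$, $R(x,t)$ is continuous in $t$, and
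$$\|g\|_2^2+\int_0^\infty\|R(t)\|_2^2\,\frac{dt}t\le C\|f\|_1 .$$
\end{Cl}

\begin{proof}
Define
$$g=2\int_0^\infty\A W_\tau v(\tau)\,d\tau,\qquad U(t)=W_tv(t)-2\int_t^\infty\A W_\tau v(\tau)\,d\tau .$$
The function $v$ is Lipschitz in $t$, and $v(t+\tau)\ge W_\tau v(t)$ for all $t,\tau>0$. Hence $U'(t)=W_t(v'(t)+\A v(t))\ge0$ for almost every $t$. The remainder is
$$R(t)=v(t)-W_tv(t)+2\int_0^\infty\A W_\tau\big(\one_{\{\tau>t\}}-W_t\big)v(\tau)\,d\tau .$$
We have $\|v(t)-W_tv(t)\|_2^2\le t\,\E(v(t))$. Expand in an orthonormal basis of eigenfunctions of $\A$, and let $a(\tau)$ be the coefficient of $v(\tau)$ for an eigenvalue $\lambda>0$. By the Cauchy--Schwarz inequality, the square of the coefficient of $g$ is at most $2\lambda\int_0^\infty a^2$. The square of the coefficient of the last term of $R(t)$ is at most
$$4\lambda\Big(\int_0^\infty a^2\Big)\int_0^\infty\lambda e^{-2\lambda\tau}\big(\one_{\{\tau>t\}}-e^{-\lambda t}\big)^2d\tau\le C\lambda te^{-2\lambda t}\,\lambda\int_0^\infty a^2 .$$
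We integrate against $dt/t$, sum over the basis and use \eqref{energy}.
\end{proof}

Put $Y=V_\kappa g$ and $Z^2=\sum_T\min_{T\le t\le2T}R(t)^2$. By \eqref{JR} and Claim~\ref{long},
\begin{equation}\label{YZ}
\|Y\|_2^2+\|Z\|_2^2\le C\|f\|_1 .
\end{equation}
From now on $\varepsilon$ ranges over $\D\cap(0,1]$. Let $\Sigma_\varepsilon=\sum_TF_T^2$, where the functions $F_T$ are given by Proposition~\ref{drops} for this value of $\varepsilon$. Since $\beta>2$, the function $\Sigma=\sum_\varepsilon\varepsilon^{\beta-2}\Sigma_\varepsilon$ satisfies
\begin{equation}\label{Sigma}
\|\Sigma\|_1\le Cn\log(n+1)\|f\|_1 .
\end{equation}

Fix $x$, which we omit from the notation. Let $[t_i,t_i']$, $i=1,\dots,k$, be nonoverlapping intervals in $(0,\infty)$, listed in increasing order. We refer to the intervals $[T,2T]$ as blocks. If $[t_i,t_i']$ contains at most one block, it splits into at most three pieces, each inside a block. Otherwise, let $a_i\le b_i$ be points where $|R|$ attains its minimum in the first and in the last block contained in $[t_i,t_i']$. Then $[t_i,a_i]\cup[b_i,t_i']$ splits into at most four pieces, each inside a block, and
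$$v(a_i)-v(b_i)\le|W_{a_i}g-W_{b_i}g|+|R(a_i)|+|R(b_i)| .$$
Each block is contained in at most one of our intervals. Therefore
$$v(t_i)-v(t_i')\le4\varepsilon+\xi_i+\eta_i,$$
where $\xi_i,\eta_i\ge0$ satisfy $\sum_i\xi_i^2\le C(\Sigma_\varepsilon+Z^2)$ and $\sum_i\eta_i^\kappa\le Y^\kappa$. Since $(\xi-\varepsilon)_+\le\xi^2/\varepsilon$ and $(\eta-\varepsilon)_+\le\eta^\kappa\varepsilon^{1-\kappa}$, we obtain
\begin{equation}\label{down}
\sum_i\big(v(t_i)-v(t_i')-6\varepsilon\big)_+\le L_\varepsilon:=C\varepsilon^{-1}(\Sigma_\varepsilon+Z^2)+\varepsilon^{1-\kappa}Y^\kappa .
\end{equation}

The increases of $v$ are controlled by its decreases. Indeed, since $0\le v\le1$, the estimate \eqref{down} for the intervals $[t_i',t_{i+1}]$ gives
$$\sum_{i=1}^k\big(v(t_i')-v(t_i)-6\varepsilon\big)\le v(t_k')-v(t_1)+\sum_{i=1}^{k-1}\big(v(t_i')-v(t_{i+1})-6\varepsilon\big)\le1+L_\varepsilon .$$
We apply this to the subfamily of intervals whose terms on the left are positive. Together with \eqref{down}, this yields
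$$\sum_i\big(|v(t_i')-v(t_i)|-6\varepsilon\big)_+\le1+2L_\varepsilon.$$

For $0<d\le1$ we have $d^\beta\le C\sum_\varepsilon\varepsilon^{\beta-1}(d-6\varepsilon)_+$, as the term with $d/24<\varepsilon\le d/12$ shows. Consequently, because $2<\kappa<\beta$,
$$\sum_i|v(t_i')-v(t_i)|^\beta\le C\sum_\varepsilon\varepsilon^{\beta-1}(1+2L_\varepsilon)\le C(1+\Sigma+Z^2+Y^\kappa).$$
By \eqref{YZ} and \eqref{Sigma}, the set where $\max(\Sigma,Z,Y)>1$ has measure at most $Cn\log(n+1)\|f\|_1$. Outside this set the $\beta$-variation of $v$ is bounded by a constant, and the theorem follows. \qed

\section{Proof of Theorem~\ref{lower}}

We use the idea of delaying the release of mass, which comes from Ornstein's example \cite{O} and from Tao's adaptation of it \cite{T}. The additional observation is that a delay is compatible with the product structure. While a particle waits in one of the two arms of a path, the corresponding coordinate stores a binary digit.

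We number the coordinates by $k=0,\dots,n-1$. Let $K$ be a positive integer, $L=2^nK$ and $\delta>0$. The $k$-th chain has state space $\{0,1\}\times\{0,\dots,L\}$, arranged as the path
$$(0,L),\dots,(0,1),(0,0),(1,0),(1,1),\dots,(1,L).$$
It jumps between $(0,0)$ and $(1,0)$ at rate $2^{-k-1}$ in each direction. For $1\le l\le L$, it jumps from $(a,l)$ to $(a,l-1)$ at rate $K$, and in the opposite direction at rate $\delta$. Its reversible probability measure gives $(a,l)$ a mass proportional to $(\delta/K)^l$.

For $0\le i<2^n$ with binary digits $i_0,\dots,i_{n-1}$, let $x(i)$ and $y(i)$ be the points whose $k$-th coordinates are $(i_k,0)$ and $(i_k,iK)$, respectively. Define $f$ by
$$f\,\m=2^{-n}\sum_{i=0}^{2^n-1}\delta_{y(i)} .$$
By reversibility, $W_tf(x)\,\m(\{x\})$ is the probability that the product chain with initial law $f\m$ is at $x$ at time $t$.

We let first $\delta\to0$ and then $K\to\infty$. In the first limit $\m(\{x(i)\})\to2^{-n}$, and the outward jumps disappear. A coordinate that starts at level $i'K$ then reaches level $0$ after a sum of $i'K$ independent exponential times of mean $1/K$. This sum tends to $i'$ in probability as $K\to\infty$. Hence, in the limit, $W_{i+1}f(x(i))$ is at least
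\begin{equation}\label{limit}
\sum_{i'=0}^{i}\ \prod_{k=0}^{n-1}\frac{1+(-1)^{i_k+i_k'}\exp\big(-2^{-k}(i+1-i')\big)}2 .
\end{equation}

Suppose that $i_l=1$. Consider the integers $i'$ such that $i'_k=i_k$ for $k>l$, $i'_l=0$, and $\sum_{k<l}i'_k2^k\le2^{l-1}$. There are at least $2^{l-1}$ of them. They are smaller than $i$ and satisfy $2^{l-1}\le i+1-i'\le2^{l+1}$. Since $(1+e^{-s})/2\ge e^{-s/2}$, each of them contributes to \eqref{limit} at least
$$\prod_{k\le l}\frac{1-\exp(-2^{l-1-k})}2\ \prod_{k>l}\exp(-2^{l-k})\ge c\,2^{-l}.$$
Different values of $l$ give disjoint sets of integers $i'$. So \eqref{limit} is at least $c\sum_li_l$.

At least half of the integers $i$ satisfy $\sum_li_l\ge n/2$. If we take $K$ large and then $\delta$ small, the corresponding points $x(i)$ have total measure greater than $1/4$, and $W_*f>cn$ at each of them. This proves the theorem. \qed

\begin{Rm}\label{smooth}
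The example can be realized with smooth coefficients. Let $m$ be a finite string with atoms in $(a,b)$. Choose smooth positive densities $w_k$ on $[a,b]$ and disjoint intervals $Q_x^k$ shrinking to the atoms $x$, so that $\int_{Q_x^k}w_k=m(\{x\})$ and the remaining mass tends to zero. Let $A^k$ be the operator of $w_k\,dx$, and let $U_k$ be the isometry that maps $\one_{\{x\}}$ to $\one_{Q_x^k}$. The embedding of $H^1(a,b)$ in $C[a,b]$ is compact. Hence the forms $\int|g'|^2+\int|g|^2w_k$ converge in norm on $H^1(a,b)$ to the coercive form $\int|g'|^2+\int|g|^2dm$. It follows that $(1+A^k)^{-1}U_k-U_k(1+A)^{-1}\to0$ in norm. Polynomial approximation gives the same for the semigroups, and this transfers the lower bound.
\end{Rm}

\begin{Rm}\label{gfunction}
The same chains show that there is no analogue of Theorem~\ref{maximal} for the heat $g$-function. Take $n=1$ and $L=\tau K$, where $\tau\ge2$ is an integer, and let $f\m$ be the unit mass at $(0,L)$. In the limit considered above, the point $x=(0,0)$ has measure $1/2$, while $W_{\tau-1}f(x)\to0$ and $W_{\tau+1}f(x)\to1+e^{-1}$. For suitable $K$ and $\delta$, the Cauchy--Schwarz inequality then gives
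$$\int_0^\infty t\,|\partial_tW_tf(x)|^2dt\ge\frac{\tau-1}2,$$
and $\tau$ is arbitrary.
\end{Rm}

\begin{thebibliography}{99}

\bibitem{BCC} J.J. Betancor, A.J. Castro and J. Curbelo, \emph{Harmonic analysis operators associated with multidimensional Bessel operators}, Proc. Roy. Soc. Edinburgh Sect. A 142 (2012), 945--974; arXiv:1003.0397.

\bibitem{BCDFR} J.J. Betancor, A.J. Castro, P.L. De N\'apoli, J.C. Fari\~na and L. Rodr\'iguez-Mesa, \emph{$L^p$-boundedness properties for the maximal operators for semigroups associated with Bessel and Laguerre operators}, arXiv:1203.0848.

\bibitem{BG} L. Boccardo and T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989), 149--169.

\bibitem{CCS1} V. Casarino, P. Ciatti and P. Sj\"ogren, \emph{The maximal operator of a normal Ornstein--Uhlenbeck semigroup is of weak type $(1,1)$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 21 (2020), 385--410.

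\bibitem{CCS2} V. Casarino, P. Ciatti and P. Sj\"ogren, \emph{On the maximal operator of a general Ornstein--Uhlenbeck semigroup}, Math. Z. 301 (2022), 2393--2413.

\bibitem{CCS3} V. Casarino, P. Ciatti and P. Sj\"ogren, \emph{Variational inequalities for the Ornstein--Uhlenbeck semigroup: the higher-dimensional case}, arXiv:2405.00497.

\bibitem{CJLL} R. Chen, R. Jiang, B. Li and H.-Q. Li, \emph{The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds}, arXiv:2609.23503.

\bibitem{DH} E.B. Davies and E.M. Harrell, \emph{Conformally flat Riemannian metrics, Schr\"odinger operators, and semiclassical approximation}, J. Differential Equations 66 (1987), 165--188.

\bibitem{Din} U. Dinger, \emph{Weak type $(1,1)$ estimates of the maximal function for the Laguerre semigroup in finite dimensions}, Rev. Mat. Iberoamericana 8 (1992), 93--120.

\bibitem{DS} N. Dunford and J.T. Schwartz, \emph{Linear operators, Part I}, Interscience, New York, 1958.

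\bibitem{JR} R.L. Jones and K. Reinhold, \emph{Oscillation and variation inequalities for convolution powers}, Ergodic Theory Dynam. Systems 21 (2001), 1809--1829.

\bibitem{LX} C. Le Merdy and Q. Xu, \emph{Strong $q$-variation inequalities for analytic semigroups}, Ann. Inst. Fourier 62 (2012), 2069--2097.

\bibitem{LLL} B. Li, J. Li and J. Li, \emph{A geometry-independent endpoint estimate for the Littlewood--Paley $g$-function generated by the Poisson semigroup}, arXiv:2610.21847.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem{M1} B. Muckenhoupt, \emph{Poisson integrals for Hermite and Laguerre expansions}, Trans. Amer. Math. Soc. 139 (1969), 231--242.

\bibitem{M2} B. Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. 44 (1972), 31--38.

\bibitem{N} A. Nowak, \emph{On the maximal operator of the hybrid Hermite--Laguerre--Jacobi semigroup}, arXiv:2611.32492.

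\bibitem{NS} A. Nowak and P. Sj\"ogren, \emph{Sharp estimates of the Jacobi heat kernel}, Studia Math. 218 (2013), 219--244.

\bibitem{NSS} A. Nowak, P. Sj\"ogren and T.Z. Szarek, \emph{Maximal operators of exotic and non-exotic Laguerre and other semigroups associated with classical orthogonal expansions}, Adv. Math. 318 (2017), 307--354.

\bibitem{O} D. Ornstein, \emph{On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. 18 (1968/69), 473--477.

\bibitem{OSS} Y. Ouyang, D. Spector and C.B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Sj} P. Sj\"ogren, \emph{On the maximal function for the Mehler kernel}, Harmonic analysis (Cortona, 1982), Lecture Notes in Math. 992, Springer, 1983, 73--82.

\bibitem{SS} D. Spector and C.B. Stockdale, \emph{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$}, arXiv:2609.05377.

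\bibitem{St} E.M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Stud. 63, Princeton Univ. Press, 1970.

\bibitem{T} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015), e27.

\bibitem{WYZ} Z. Wang, J. Yu, F. Zhang, X. Zhang and S. Zhao, \emph{The Lebesgue differentiation theorem in infinite dimensions}, arXiv:2612.15441.

\end{thebibliography}

\end{document}
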